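\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{Locus configurations of rank at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible complex locus configurations of rank at least five. They are the Coxeter configurations and the three families $A_{n,1}(k)$, $A_{n,2}(k)$, $C_{n,1}(m,l)$. No assumption is made on reality, on the linear relations between the vectors, or on the non-degeneracy of their span. As an application, every irreducible affine locus configuration of rank at least four is linear.
\end{abstract}
\maketitle

\section{Introduction}

Locus configurations were introduced by Chalykh, Feigin and Veselov \cite{CFV}. They describe the rational Calogero--Moser type operators which have a Baker--Akhiezer function. In the plane they are given by the Berest--Lutsenko construction \cite{BL,CFV} (see also \cite{M}). In higher dimensions their classification is an open problem, posed in \cite{CFV} and discussed more recently in \cite{BC}. Chalykh and Veselov \cite{CV} solved it for the systems consisting of all the vectors $\mu_ie_i-\mu_je_j$, and in this way found the family $A_{n,2}(k)$.

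We show that from rank five on the assumption on the form of the vectors can be dropped altogether: the configurations listed in \cite{CV} are the only irreducible ones (Theorem \ref{main}). In ranks three and four we obtain only partial results (Propositions \ref{two}--\ref{four}), and the full classification there remains open.

The proof projects the configuration from one of its planes and uses Hirzebruch's inequality \cite{H} to find a small subsystem of rank four containing that plane. This idea comes from Kelly's proof of the complex Sylvester--Gallai theorem \cite{K}. Incidence inequalities have also been applied to real $\vee$-systems by de Borbon and Veselov \cite{BV}. The results of \cite{CV} for $A_2$ and $A_3$ are our starting point.

\section{Calogero--Moser operators and locus configurations}

Let $\A$ be a finite set of pairwise non-collinear, non-isotropic vectors in a complex Euclidean space, with positive integer multiplicities $m_\alpha$. Put $g_\alpha=m_\alpha(m_\alpha+1)$. The operator
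$$L=-\Delta+\sum_{\alpha\in\A}\frac{g_\alpha(\alpha,\alpha)}{(\alpha,x)^2}$$
depends only on the directions of the vectors, so we rescale them freely. For directions not in $\A$ we put $m=g=0$.

The \emph{rank} of $\A$ is the dimension of its span $V$. The scalar product on $V$ may have a radical. We call $\A$ \emph{irreducible} if it is not a union of two non-empty mutually orthogonal subsets. A \emph{subsystem} is the intersection of $\A$ with a subspace, and we identify it with its span. A \emph{plane} is a subsystem of rank two. It is \emph{thick} if it has at least three vectors, and a \emph{triple} if it has exactly three.

By \cite[Theorem 4.1]{CFV}, $\A$ is a \emph{locus configuration} precisely when for every plane $\Pi$ and every $\alpha\in\Pi$
\begin{equation}\label{loc}
\sum_{\beta\in\Pi\setminus\alpha}g_\beta(\beta,\beta)(\alpha,\beta)^{2s-1}=0,\qquad s=1,\dots,m_\alpha,
\end{equation}
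where the vectors $\beta$ are scaled to be congruent modulo $\alpha$. All configurations below are locus configurations. The equation with $s=1$ gives the following rule.

\medskip
(R) \emph{If $(\alpha,\beta)\ne0$, the plane of $\alpha,\beta$ contains a third vector not orthogonal to $\alpha$.}
\medskip

The basic examples are the Coxeter configurations with invariant multiplicities. To describe the others, let $f_i$ be orthogonal vectors with $(f_i,f_i)=\ep_i\neq0$, and write $A(\ep_1,\dots,\ep_N)$ for the set of all $f_i-f_j$. A common factor of the $\ep_i$ is irrelevant. For an integer $k$ put $k^*=\max(k,-1-k)$. The following are locus configurations \cite{CFV,CV}.
\begin{itemize}
\item $A_{n-1,1}(k)=A(1,\dots,1,k)$ and $A_{n-1,2}(k)=A(1,\dots,1,k,-1-k)$, with $n$ ones and $k\ne0,-1$. The vectors $f_i-f_j$ with $i,j\le n$ have multiplicity $k^*$, and the others have multiplicity $1$.
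\item $C_{n,1}(m,l)$, where $\ep_1=\dots=\ep_n=1$ and $\ep_0=k=\frac{2m+1}{2l+1}$ is an integer, $|k|\ge3$. It consists of $f_i\pm f_j$, $f_i$, $f_i\pm f_0$, $f_0$ ($1\le i,j\le n$), with multiplicities $k^*,m^*,1,l^*$. The vector $f_0$ is absent if $l^*=0$.
\end{itemize}
All of them have a non-degenerate span. In rank three we call $A_3$, $A_{2,1}(k)$, $A_{1,2}(k)$ the configurations of \emph{type $A$}, and $B_3$, $C_{2,1}(m,l)$ those of \emph{type $C$}. Together they are called \emph{standard}.

We use two results of \cite{CV}. First, every locus configuration $A(\ep_1,\dots,\ep_4)$ is of type $A$ \cite[Theorem 1]{CV}. Second, a triple $\alpha_1+\alpha_2+\alpha_3=0$ is $A(\ep_1,\ep_2,\ep_3)$ with $\ep_i=-(\alpha_j,\alpha_k)$. These parameters are non-zero by (R), and \cite[Proposition 1]{CV} says that, up to order and a common factor,
\begin{equation}\label{tr}
(\ep_1,\ep_2,\ep_3)=(1,1,k),\quad k\in\mathbb Z\setminus\{0,-1\},\qquad\text{or}\qquad \ep_1+\ep_2+\ep_3=0.
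\end{equation}
The multiplicities are equal for $k=1$, are $1,1,k^*$ for the other $k$, and are $1,1,1$ in the last case. In all cases $\ep_3$ is a rational multiple of $\ep_1+\ep_2$.

\begin{lemma}\label{span}
Let $\A$ be irreducible.

(i) The vectors of $\A$ not orthogonal to a given $\alpha\in\A$ span $V$.

(ii) If $\A'\ne\A$ is another locus configuration in $V$, then the vectors whose multiplicities in $\A$ and $\A'$ differ span $V$.
\end{lemma}

\begin{proof}
Let $\gamma$ be one of the vectors in question, $U$ their span, and $\beta\in\A\setminus U$. We claim that $(\beta,\gamma)=0$. In (i), (R) would otherwise give a vector $\gamma+\lambda\beta\in U$ with $\lambda\ne0$. In (ii), the two configurations differ in the plane of $\beta,\gamma$ only at $\gamma$, and we subtract their first equations \eqref{loc} at $\beta$.

So $\A\setminus U$ is orthogonal to $U$. It is not the whole of $\A$, since $\gamma$ is non-isotropic. By irreducibility it is empty.
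\end{proof}

A subsystem is \emph{symmetric} about its vector $\alpha$ if the reflection $s_\alpha$ preserves it together with the multiplicities. If $\A$ itself is symmetric about $\alpha$, we call $\alpha$ a \emph{mirror}. We shall often apply Lemma \ref{span}(ii) with $\A'=s_\alpha\A$.

The reflections in the mirrors generate a finite group. This group has no non-zero fixed vector in the span of the mirrors, so that span is non-degenerate. Finite groups generated by complex orthogonal reflections are complexified Coxeter groups (see \cite[Section 4.1]{CFV}). Hence the mirrors form a Coxeter configuration.

\section{Locus configurations of rank three}

In this section $\A$ is irreducible of rank three.

\begin{lemma}\label{coord}
Suppose that every vector of $\A$ lies in a coordinate plane of an orthogonal basis $e_1,e_2,e_3$ with $\ep_i=(e_i,e_i)\ne0$. Then $\A$ is standard.
\end{lemma}

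\begin{proof}
Let $X_{ij}$ be the set of $x\ne0$ with $e_i-xe_j\in\A$. By (R), $X_{ij}X_{jk}\subset X_{ik}$. By irreducibility all these sets are non-empty. After rescaling the basis they all equal the group $\mu_r$ of $r$-th roots of unity.

The triples $A(\ep_1,\ep_2,\zeta^2\ep_3)$, $\zeta\in\mu_r$, show that $\zeta^2$ is rational, so $r$ divides $4$. If $r=4$, non-isotropy gives $\ep_i\ne\pm\ep_j$. Then \eqref{tr} requires $\ep_1+\ep_2\pm\ep_3=0$ for both signs, which is impossible. If $r=1$, some $e_i$ belongs to $\A$ because the rank is three, and (R) fails at $e_i$. So $r=2$.

By \eqref{tr} the vectors $e_i\pm e_j$ have the same value $g_{ij}$ of $g$, and $g_{ij}=2$ unless $\ep_i=\ep_j$. Let $m_i\ge0$ be the multiplicity of $e_i$. The first equation \eqref{loc} at $e_i+e_j$ reads
$$(8g_{e_i}+g_{ij})\ep_i^2=(8g_{e_j}+g_{ij})\ep_j^2.$$
Hence the numbers $(2m_i+1)\ep_i$ agree up to sign. The reciprocals of three odd integers cannot add up to zero. So $(\ep_1,\ep_2,\ep_3)$ is $(1,1,k)$ with $k$ odd, and $\A$ is $D_3=A_3$, $B_3$ or $C_{2,1}(m,l)$.
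\end{proof}

Fix $\alpha\in\A$ with $(\alpha,\alpha)=1$, and let $\Pi_j$ be the thick planes through $\alpha$. There are at least two of them, by Lemma \ref{span}(i). Write the other vectors of $\Pi_j$ as
$$v_j+x\alpha,\quad x\in X_j,\qquad\text{where } (v_j,\alpha)=0,$$
and put $q_{ij}=(v_i,v_j)$, $q_j=q_{jj}$. By (R) the set $X_j^*=X_j\setminus\{0\}$ has at least two elements. The vectors outside all $\Pi_j$ are orthogonal to $\alpha$. We call them \emph{light}.

\begin{prop}\label{two}
If some $\alpha\in\A$ lies in exactly two thick planes, then $\A$ is standard.
\end{prop}

\begin{proof}
Write the light vectors as $v_2-\lambda v_1$, $\lambda\in\Lambda$. For $(x,y)\in X_1\times X_2$ other than $(0,0)$, either $y/x\in\Lambda$ or $xy=-q_{12}$. Hence $|X_j|\le|\Lambda|+1$. Rule (R) at a light vector gives $\lambda X_1^*=X_2^*$.

If $|\Lambda|=1$, we have six vectors $\alpha_{ij}$ with the linear relations of the root system $A_3$. By (R), $\alpha_{ij}\perp\alpha_{kl}$ for distinct indices. So $(\alpha_{ij},\alpha_{ik})$ depends only on $i$, and $\A=A(\ep_1,\dots,\ep_4)$ is of type $A$.

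Let $|\Lambda|\ge2$. The group of scalings preserving $X_2^*$ has order $r\ge|\Lambda|$, so $X_2^*$ is a single orbit. We may assume that $X_1^*=X_2^*=\mu_r$ and $1\in\Lambda$. For fixed $\lambda\in\Lambda$, the triple corresponding to $(x,\lambda x)$ has $\ep_3=\lambda^2x^2+\lambda q_{12}$, while $\ep_1,\ep_2$ do not depend on $x$. So the numbers $x^2+q_{12}/\lambda$, $x\in\mu_r$, lie on a real line through $0$. Thus $r$ is $2$ or $4$. If $r=4$, then $|\Lambda|\ge3$ and all $q_{12}/\lambda$ are real, so $q_{12}=0$.

If $q_{12}=0$, then $q_1,q_2$ are parameters of a triple, hence non-zero, and Lemma \ref{coord} applies.

Otherwise $X_1=X_2=\Lambda=\{\pm1\}$. In the orthogonal basis $e_1=\alpha$, $e_{2,3}=(v_1\pm v_2)/2$ the configuration consists of the $e_i$ and $e_1\pm e_2\pm e_3$. Put $n_i=(e_i,e_i)$ and $N=n_1+n_2+n_3$. The triples through $e_i$ are $A(2n_i,2n_i,N-2n_i)$. So $2n_i/N=1/(k_i+1)\le1/2$ with $k_i\in\mathbb Z\setminus\{0,-1\}$. But these three numbers add up to $2$, a contradiction.
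\end{proof}

\begin{prop}\label{three}
Suppose that $\alpha$ lies in exactly three thick planes, one of which is a triple, and that there is at most one light vector. Then $\A$ is standard.
\end{prop}

\begin{proof}
Let $|X_3|=2$ and suppose that $\A$ is not standard. By Proposition \ref{two} every vector lies in at least three thick planes. Call a thick plane a \emph{node} if it contains neither $\alpha$ nor a light vector. A node is a triple with one vector in each $\Pi_j$, and every element of every $X_j$ occurs in a node.

Regard the nodes as the edges of a bipartite graph on $X_1\sqcup X_2$. Along a path the two elements of $X_3$ alternate, so every two steps shift the coordinate in $X_1$ by the same non-zero number. Hence there are no cycles, and some vertex, which we call an \emph{end}, lies in only one node. Its third thick plane contains a light vector $\beta$.

Scale the $v_j$ to be congruent modulo $\beta$. Then $\sum\lambda_jv_j=0$ with $\sum\lambda_j=0$ and all $\lambda_j\ne0$. The nodes are the solutions $(x_1,x_2,x_3)\in X_1\times X_2\times X_3$ of $\sum\lambda_jx_j=0$ with distinct entries. Equal entries correspond to planes through $\beta$. Unequal numbers $x\in X_i$, $y\in X_j$ ($i\ne j$) occur together in a node if and only if $xy\ne-q_{ij}$.

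\smallskip
\emph{Case 1: $\beta\perp v_j$ for some $j$.} By (R) the other two sets $X_i$ coincide, and their elements label the thick planes through $\beta$. So $j=3$ and $X_1=X_2=X$ with $|X|\ge3$. Looking at an end, we get $|X|=3$.

The relation $xy\ne-q_{12}$ is symmetric, and each element of $X$ is so related to another one. So we can write $X=\{a,b,c\}$ with $(b,a)$, $(b,c)$, $(a,b)$, $(c,b)$ occurring in nodes. Since $|X_3|=2$, this gives $\lambda_1=\lambda_2$ and
$$2v_3=v_1+v_2,\qquad X_3=\{\tfrac{a+b}2,\tfrac{b+c}2\},\qquad q_{12}=-ac,\qquad q_{13}=q_{23}.$$
No node contains $c\in X_1$ and $\frac{a+b}2\in X_3$. Hence $a+b=2c$ or $2q_{13}=-c(a+b)$. Likewise $b+c=2a$ or $2q_{13}=-a(b+c)$. The two first alternatives together give $a=c$. The two second ones give $b=0$ and $q_1=0$, so that $v_1\in\A$ is isotropic.

Up to symmetry and scaling we therefore have $(a,c,b)=(s-1,s,s+1)$ and $2q_{13}=-(s-1)(2s+1)$. The nodes containing $(a,b)$ and $(c,b)$ are
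$$A(s-1,\,s-1,\,-3s-1)\qquad\text{and}\qquad A(2s+1,\,2(2s+1),\,-2s).$$
By \eqref{tr} the second requires $s=-\frac14$ or $s=-\frac34$. The first then has $k=\frac15$ or $k=-\frac57$, which is impossible.

\smallskip
\emph{Case 2: $\beta$ is orthogonal to no $v_j$.} Now each element of $X=X_1\cup X_2\cup X_3$ lies in at least two of the sets, and $|X|\ge3$. Let $X_3=\{a,b\}$ with, say, $a\in X_1$. A node with first entry $a$ has third entry $b$, so it is unique. As $a\ne0$, we get $|X_2\setminus\{a\}|\le2$ and $|X|\le4$.

Let $|X|=3$. Any two nodes differ by an affine map of $\mathbb C$ permuting $X$, and no entry is the same in all nodes. So $X$ is an equilateral triangle. Since $|X_3|=2$, there are exactly two nodes, $(x_2,x_3,x_1)$ and $(x_3,x_1,x_2)$. Also $X_j=X\setminus\{x_j\}$ and $\sum\lambda_jx_j=0$. Then $q_{ij}=-x_ix_j$ for $i\ne j$, and by linearity also for $i=j$. The parameters of $\Pi_3$ are
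$$x_1(x_1-x_2),\qquad x_2(x_2-x_1),\qquad x_1x_2-x_3^2.$$
Their sum is $x_3(x_1+x_2-2x_3)\ne0$, so $x_1/x_2$ is rational by \eqref{tr}. The same holds for $x_2/x_3$, which is impossible for an equilateral triangle.

Let $|X|=4$. Then $b\notin X_2$, so $b\in X_1$, and the argument used for $a$ gives $|X_2|=2$. Thus $X_2=\{c,d\}$ and $X_1=\{a,b,c,d\}$. Each element of $X_1$ lies in exactly one node, and we may take those through $a,b$ to be $(a,c,b)$ and $(b,d,a)$. Hence $a+b=c+d$ and $ad=bc=-q_{12}$. After scaling,
$$a=-b=1,\qquad c=-d=\sigma,\qquad 2v_2=(1+\sigma)v_1+(1-\sigma)v_3,\qquad q_{12}=\sigma.$$
Since $\sigma\ne-1$, the node through $\sigma\in X_1$ is $(\sigma,-\sigma,-1)$. So $\sigma^2+4\sigma=1$ and $q_{13}=-\sigma$. It follows that
$$4(q_2+\sigma^2)=(1-\sigma)^2(q_3+1)\ne0.$$
By \eqref{tr} for $\Pi_2$ and $\Pi_3$, the numbers $q_2/\sigma^2$ and $q_3$ are rational. But $(1-\sigma)^2/\sigma^2=2\sigma+10$ is irrational, a contradiction.
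\end{proof}

\section{Planes of a locus configuration}

Fix $\alpha\in\A$. In this section ``symmetric'' means symmetric about $\alpha$. The thick planes through $\alpha$ define \emph{thick points} in the projective space $\mathbb P(\alpha^\perp)$, and the vectors outside these planes define \emph{light points}. Rule (R) implies the following.

\medskip
(X) \emph{If a light point $\rho$ is not orthogonal to a thick point $u$, then the line $\rho u$ contains another thick point not orthogonal to $\rho$.}
\medskip

For a triple $A(\ep_1,\ep_2,\ep)$ with $\alpha=f_1-f_2$, call the unordered pair $(\ep_1:\ep_2)$ its \emph{ratio}. The triple is symmetric exactly when $\ep_1=\ep_2$. Its other two vectors are
\begin{equation}\label{norm}
v+\frac{\ep_1}{\ep_1+\ep_2}\alpha,\qquad v-\frac{\ep_2}{\ep_1+\ep_2}\alpha,
\end{equation}
where $v\perp\alpha$, $(v,v)=c+\ep$ and $c=\ep_1\ep_2/(\ep_1+\ep_2)$. When dealing with non-symmetric triples of one ratio, we fix $\ep_1,\ep_2$ and the scale of $\alpha$. Each triple is then represented by a unique vector $v$.

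By inspection, a standard subsystem through $\alpha$ is a line of one of three kinds.
\begin{itemize}
\item[(a)] It has one light point and two thick points, which are triples of the same ratio and are not orthogonal. In the non-symmetric case their vectors satisfy $(v,v')=c$, and the light point is $v-v'$. In that case we take $(\ep_1,\ep_2)$ to be $(1,k)$ with $|k|\ge2$, or $(k,-1-k)$ with $k\ge2$. Then $c>0$, the parameters $\ep,\ep'$ are integers different from $0,-1,c$, and one of them is $1$.
\item[(b)] It has two light points and two thick points. Each thick point is a symmetric triple or a symmetric plane $\{\alpha,v,v\pm\alpha\}$.
\item[(c)] It has three thick points. In the non-symmetric case two of them are triples $o\pm f$ of ratio $(1:k)$, with $k$ odd and $|k|\ge3$. Here $f$ is light, $(f,f)=1$, $(f,o)=0$ and $(o,o)=c$. The third thick point is $o$, the \emph{centre}. If the centre is a triple, its ratio is $(1:\frac{k-1}2)$.
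\end{itemize}
Kind (a) is type $A$. Kinds (b) and (c) are type $C$, with $\alpha=f_i$ and $\alpha=f_i\pm f_j$ respectively.

An \emph{extension} of a thick plane $\Pi$ is an irreducible subsystem of rank three containing it. Every vector outside $\Pi$ and not orthogonal to $\Pi$ lies in an extension. So the extensions span any irreducible configuration of rank at least three.

\begin{prop}\label{four}
Let $\A$ be irreducible of rank four. Let $\Pi\ni\alpha$ be a non-symmetric thick plane which meets the radical only in $0$ and has at most three extensions $B_j$. Then all $B_j$ are standard.

Moreover, suppose that there are three extensions. Then either $\alpha$ lies in exactly two thick planes of each, or this holds for two of them, and their thick planes through $\alpha$ other than $\Pi$ span a subsystem of kind (c).
\end{prop}

\begin{proof}
In the projective plane $\mathbb P(\alpha^\perp)$ the plane $\Pi$ is a point $p$, and the $B_j$ are lines $L_j$ through $p$. Let $Y_j$ be the set of thick points of $L_j\setminus p$. It contains a non-symmetric point, by Lemma \ref{span}(ii). If $|Y_j|=1$, then $B_j$ is standard by Proposition \ref{two}. So we may assume that not all $|Y_j|$ equal $1$.

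The light points off the $L_j$ lie on the line $E=p^\perp$. A \emph{transversal} is a line not through $p$ with at least two thick points. By Propositions \ref{two} and \ref{three}, a transversal is standard if it has only two thick points, or if it differs from $E$ and one of its thick points is a triple.

\smallskip
\emph{Two extensions.} Let $|Y_1|\ge2$. A transversal other than $E$ has at most one light point, so it is of kind (a). As its light point lies on $E$, neither of its thick points does. Hence $E$ is not a transversal. All points of $Y_1\cup Y_2$ are therefore triples of one non-symmetric ratio, with the same non-zero value of $(v,p)$.

Let $d$ be the difference of two of the vectors representing $Y_1$, and let $v'\in Y_2$. Then $d$ is orthogonal to $p$ and $v'$. So $p,d$ is an orthogonal basis of $L_1$, and $p$ is non-isotropic. Scale $p$ so that the points of $Y_1$ are $p+\sigma d$. Then $(p,p)=(p,v')=c$ and $\sigma^2(d,d)=\ep\ne0$. By (X), a light point of $L_1$ is orthogonal to $v'$, so it is $d$. Lemma \ref{coord} now applies to $B_1$, with the basis formed by $d$ and the two vectors \eqref{norm} for $v=p$. The same argument applies to $B_2$ if $|Y_2|\ge2$.

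\smallskip
\emph{Three extensions.} We proceed in four steps.

\smallskip
\emph{Step 1: some $Y_j$ contains a non-symmetric triple.} Suppose not. By (a) and (b), every transversal through a non-symmetric point $b_j\in Y_j$ has three thick points. Choose affine coordinates on the $L_j\setminus p$ in which collinearity reads $y_1+y_2+y_3=0$. Then $Y_3=-b_1-Y_2$, which determines $b_1$. So each $b_j$ is unique, and all $Y_j$ have the same size.

By Lemma \ref{span}(ii), the line joining $b_1$ to a symmetric point of $Y_2$ contains $b_3$, and similarly for the other indices. Hence $Y_j=\{b_j,u_j\}$, where $u_j$ lies on the line joining the other two points $b_i$. The lines $u_iu_j$ are exactly the transversals with two thick points. By (X), a light point of $L_2$ lies on $u_1u_3$, so there is at most one.

If $u_2$ is a triple, then $B_2$ is of kind (c) by Proposition \ref{three}. This is impossible, since neither $b_2$ nor $u_2$ is a non-symmetric triple.

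Otherwise $u_2$ is a plane with four vectors as in (b). On the transversal $b_1u_2b_3$ use the notation of Section 3, with $v_1+v_2+v_3=0$ and $X_2=\{0,\pm1\}$. The finitely supported functions
$$\nu_j(x)=(g_{v_j+x\alpha}-g_{v_j-x\alpha})(q_j+x^2),\qquad j=1,3,$$
are odd and non-zero. Subtracting the first equations \eqref{loc} at $v_2+y\alpha$ for $\A$ and $s_\alpha\A$, we get
$$\nu_1(x)(q_{12}+xy)=\nu_3(x+y)\bigl(y(x+y)-q_{23}\bigr),\qquad y=0,1.$$
Since $q_{12}+q_{23}=-q_2\ne0$, the case $y=0$ gives $\nu_3=\lambda\nu_1$ with $\lambda\ne1$. Let $M=\sum\nu_1(x)x^n$ be the first non-zero moment of $\nu_1$, so that $n\ge1$. Multiplying the equation for $y=1$ by $x^{n-1}$ and summing gives $M=\lambda M$, a contradiction.

\smallskip
We now choose a ratio. If there are non-symmetric transversals of kind (c), take their ratio $(1:k)$ with the largest $|k|$. Otherwise take the ratio of any triple given by Step 1. Call the triples of this ratio in the $Y_j$ \emph{main} points. A standard transversal through a main point is of kind (a) with two main points, or of kind (c) with two main points and a centre which is not main.

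\smallskip
\emph{Step 2: all transversals through main points are standard.} An exception could only be $E$, with three thick points $e_j\in Y_j$ and at least two light points.

In that case at least two of the $Y_j$ have points off $E$. Indeed, suppose that $u\in Y_1$ is off $E$ and $Y_2,Y_3\subset E$. Then $ue_2$ is of kind (a), so $u$ is not orthogonal to $E$. This contradicts (X) for one of the light points of $E$.

A transversal through $e_j$ other than $E$ has no light point off the lines $L_i$. So it is of kind (a) as soon as it contains a main point. These transversals connect all points of the $Y_i$, so all these points are main. For $u\in Y_i$ off $E$ and $\{i,j,l\}=\{1,2,3\}$ we get $u-e_j\in L_l$ and $u-e_l\in L_j$. Hence $u\equiv e_j+e_l$ modulo $p$. As this holds for two values of $i$, we have $e_1+e_2+e_3=0$. Then $(e_i,e_i)=(u,e_j+e_l)=2c$. So $\ep=c$, contrary to (a).

\smallskip
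\emph{Step 3: some main point lies on a transversal of kind (c).} Otherwise all points of the $Y_j$ are main and all transversals are of kind (a). Take $v_1\in Y_1$, $v_2\in Y_2$ and, say, distinct $u,u'\in Y_3$. The matrix with entries $\ep^{(i)}\delta_{ij}+c$ has determinant $\prod\ep^{(i)}\,(1+c\sum1/\ep^{(i)})$. All points with $\ep\ne1$ lie in one $Y_j$, and always $1/\ep\ge-1/2$. So this determinant is non-zero for the parameters of $v_1,v_2,u$, and also for those of $v_1,v_2,u,u'$. Therefore $\alpha^\perp$ is non-degenerate and $(u,u')\ne c$.

Thus the light point $\rho=u-v_1$ is not orthogonal to $u'$. By (X), $\rho$ is proportional to $u'-v$ for some $v\in Y_1\cup Y_2$. Since $\rho\perp Y_2$ and $(u'-v,v)\ne0$, we have $v\in Y_1$. Then $v-v_1$ is orthogonal to $u,u',v_2$, so $v=v_1$ and $u'=u$, a contradiction.

\smallskip
\emph{Step 4: conclusion.} Let the transversal of Step 3 have the points $v_+=o+f\in Y_1$, $v_-=o-f\in Y_2$ and $o\in Y_3$. Since $f$ is orthogonal to $o$ and $p$, we have $L_3=f^\perp$. By (X), $s_f$ exchanges $Y_1$ and $Y_2$.

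The point $f$ is the same for all such transversals with centre on $L_3$. Indeed, it lies on the harmonic conjugate of $L_3$ with respect to $L_1,L_2$. Two such points would make this line orthogonal to $L_3$, and then $p$ would be in the radical.

Suppose that $Y_1$ has a point $u\ne v_+$. It is not main, for otherwise $uo$ would be of kind (c) and would pass through $f$. So $u$ is the centre of $uv_-$. By the previous paragraph, applied to $L_1$, the point $u$ is unique and all $Y_j$ have two points. The transversals $v_+v_-$, $uv_-$ and $s_f(uv_-)$ account for three of the four pairs in $Y_2\times Y_3$. So by (X) the line $L_1$ has at most one light point, and $B_1$ is of kind (c) by Proposition \ref{three}. Comparing ratios, we see that its centre is $u$. With suitable scaling, $v_+=u+f'$ and $p=u-f'$, so $(v_+,p)=c-1$ and $(u,p)=c$. But the light points of $v_+v_-$ and $uv_-$ lie on $E$, which gives $(v_+,p)=(v_-,p)=\pm(u,p)$. This is impossible, because $c=k/(k+1)\ne1/2$.

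So $|Y_1|=|Y_2|=1$, and there is a point $u\ne o$ in $Y_3$. The transversal $uv_+$ is of kind (a). Hence $u=o+d$ with $d\perp o$ and $(d,d)\ne0$, and $\rho=d-f$ is light. The only point of $L_3$ orthogonal to $\rho$ is $o$. By (X), every other thick point of $L_3$ lies on $\rho v_+$ or $\rho v_-$. So the thick points of $L_3$ are just $o,u,p$. By (X) again, a light point of $L_3$ is orthogonal to $v_+$, so it is $d$. Proposition \ref{three} shows that $B_3$ is standard.
\end{proof}

Given a finite set of points, call a line \emph{short} if it contains two or three of them. We use Hirzebruch's inequality \cite{H} in the following dual form (see \cite{P} for this range of $n$).

\medskip
(H) \emph{A set of $n$ non-collinear points in $\mathbb{CP}^2$ has at least $n$ short lines, unless $n-1$ of the points are collinear.}
\medskip

In the exceptional case every point lies on a two-point line. In all cases there are at least three short lines.

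\begin{prop}\label{planes}
Let $\A$ be irreducible of rank at least five. Then every thick plane either contains a non-zero vector of the radical, or is a Coxeter configuration, or is one of the following:
\begin{itemize}
\item $T_k=A(1,1,k)$ with an integer $k$, $|k|\ge2$;
\item $T'_k=A(1,k,-1-k)$ with an integer $k\ge2$;
\item the plane $Q=\{f_1,f_0,f_1\pm f_0\}$ of $C_{2,1}(m,l)$ with $l^*\ge1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Pi$ be a thick plane of neither of the first two sorts. It is non-symmetric about one of its vectors. Its extensions are points spanning $\mathbb P(V/\Pi)$. Choose a projective plane spanned by three of them. If $\Pi$ is degenerate, choose one of the three not orthogonal to the kernel of $\Pi$; then at most one line of our projective plane is orthogonal to that kernel.

By (H) there is a short line to whose subsystem Proposition \ref{four} applies. So $\Pi$ lies in a standard configuration. The planes listed are the non-Coxeter planes of such configurations.
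\end{proof}

\section{Locus configurations of higher rank}

\begin{theorem}\label{main}
Up to an orthogonal transformation, the irreducible locus configurations of rank at least five are:

(1) the Coxeter configurations $A_n,B_n,D_n,E_6,E_7,E_8$ with invariant multiplicities;

(2) $A_{n,1}(k)$;

(3) $A_{n,2}(k)$;

(4) $C_{n,1}(m,l)$.
\end{theorem}

\begin{proof}
By Kelly's theorem \cite{K}, a finite non-coplanar set in a complex projective space has a two-point line. So $\A$ contains an orthogonal pair, and $\alpha$ together with the radical never spans $V$. By Lemma \ref{span}(ii), $\alpha$ is a mirror whenever all planes through it which avoid the radical are symmetric about it. In particular, by Proposition \ref{planes}, \emph{every vector of multiplicity greater than $1$ is a mirror}.

If none of $T_k,T'_k,Q$ occurs, all vectors are mirrors and we have case (1). Otherwise we choose such a plane $\Pi$ as specified below. It is non-degenerate. We regard its extensions as points of $\mathbb P(V/\Pi)$, and call a projective plane spanned by them a \emph{section}. By Proposition \ref{four}, all points of a short line are standard. By (H), we obtain:

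\medskip
(P) \emph{A section with at most three standard points contains no other extensions.}
\medskip

It suffices to show that the extensions of $\Pi$ are those of a configuration $\A'\subset V$ from our list. Then $\A$ and $\A'$ differ at most in $\Pi^\perp$, so they coincide by Lemma \ref{span}(ii).

\smallskip
\emph{Case 1: $Q$ occurs.} Take $\Pi=Q$. A standard extension adds the vectors $w$, $w\pm f_1$, $w\pm f_0$, where $w\perp\Pi$ is a unit vector. The vectors $f_1,w,w\pm f_1$ have multiplicities greater than $1$, so they are mirrors. Two standard extensions therefore give an irreducible Coxeter configuration of rank three with two planes of type $B_2$. It must be $B_3$, so $w\perp w'$. By (P) all extensions are standard, and $\A=C_{n,1}(m,l)$.

\smallskip
From now on $Q$ does not occur. By Proposition \ref{planes}, the squared cosine between two non-orthogonal vectors of $\A$ is given by the following table.
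\begin{center}
\begin{tabular}{l|l}
plane & $\cos^2$\\ \hline
meeting the radical & $1$\\
Coxeter & in $(0,1)$, with $4\cos^2$ an algebraic integer\\
$T_j$, pairs including $f_1-f_2$ & $1/(2(j+1))$\\
$T_j$, the remaining pair & $j^2/(j+1)^2$\\
$T'_j$ & rational, and negative or greater than $4$
\end{tabular}
\end{center}

We shall take $\Pi=A(\ep_1,\ep_2,\ep_3)$ so that every extension of type $A$ is $A(\ep_1,\ep_2,\ep_3,1)$. Put $\theta=(\sum1/\ep_a)^{-1}$. Write the vectors of $\Pi$ as $\xi_a-\xi_b$, where the $\xi_a$ lie in its span and $(\xi_a,\xi_b)=\ep_a\delta_{ab}-\theta$. The $i$-th extension of type $A$ adds three vectors $\beta_{ai}=\xi_a+w_i$ with $w_i\perp\Pi$, and
$$(w_i,w_j)=\kappa_{ij}+\theta,\qquad(\beta_{ai},\beta_{bj})=\ep_a\delta_{ab}+\kappa_{ij},\qquad\kappa_{ii}=1.$$
In all cases below $\theta>0$. So if $\kappa_{ij}=0$ for all $i\ne j$, the $w_i$ are linearly independent. We write $\kappa$ for one of the $\kappa_{ij}$, $i\ne j$.

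\smallskip
\emph{Case 2: some $T'_k$ occurs.} Take $\Pi=A(1,k,-1-k)$. Its standard extensions are all of type $A$. The $\beta_{1i}$ have multiplicity $k$ and are mirrors, so $\kappa+1\in(-2,2)$. The pair $\beta_{1i},\beta_{3j}$ has $\cos^2=-\kappa^2/(2k)$. If $\kappa\ne0$, its plane must be $T_{-1-k}$, which gives $\kappa=-1$.

In that case the pairs $\beta_{2i},\beta_{2j}$ and $\beta_{3i},\beta_{3j}$, all of multiplicity $1$, have the cosines $1-\frac2{k+1}$ and $1+\frac2k$. By the table both have the form $1-1/N$ with $N\in\mathbb Z$. So $k$ is both odd and even, which is absurd.

Hence $\kappa=0$. By (P) all extensions are standard, and $\A=A_{n,2}(k)$.

\smallskip
In the remaining cases no $T'_k$ occurs. Take $\Pi=T_k$ with $|k|$ maximal, preferring $k=2$ to $k=-2$.

\smallskip
\emph{Case 3: $k=-2$.} Now $T_{-2}$ is the only plane $T_j$ present, and all standard extensions are of type $A$. The pairs $\beta_{1i},\beta_{3j}$ and $\beta_{3i},\beta_{3j}$ have $\cos^2=-\kappa^2/2$ and $\cos^2=(\kappa-2)^2$. The table leaves only $\kappa=0$ and $\kappa=1$.

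Suppose that $\kappa=1$. Then $r=w_i-w_j\ne0$ is orthogonal to $\Pi$, $w_i$ and $w_j$. A pair with $\cos^2=1/4$ spans a Coxeter plane, so $\beta_{1i}-\beta_{2j}=\xi_1-\xi_2+r$ belongs to $\A$. For the same reason we can start from $\beta_{2i}$, and alternately add $\xi_1-\xi_2+r$ and subtract $\xi_1-\xi_2$, without leaving $\A$. This produces infinitely many vectors, a contradiction.

So $\kappa=0$, and (P) gives $\A=A_{n,1}(-2)$.

\smallskip
\emph{Case 4: $k\ne-2$.} By maximality of $|k|$, an extension of type $C$ consists of $f_a\pm f_b$, $f_1$, $f_2$, where $(\ep_1,\ep_2,\ep_3)=(1,1,k)$ and $f_a-f_b=\xi_a-\xi_b$.

The vectors $\beta_{1i},\beta_{2i},\beta_{1j},\beta_{2j}$ are mirrors, and they lie in an irreducible Coxeter configuration of rank three. So both $\kappa$ and $\kappa+1$ are among $0$, $\pm1$, $\pm\sqrt2$, $(\pm1\pm\sqrt5)/2$. Thus $\kappa$ is $0$, $-1$ or $(-1\pm\sqrt5)/2$. In the last case $\kappa$ is a unit, and for the pair $\beta_{1i},\beta_{3j}$ the number $4\cos^2=2\kappa^2/(k+1)$ is irrational but is not a positive algebraic integer. This contradicts the table. So $\kappa\in\{0,-1\}$. For $k=2$ the value $-1$ is excluded too, since the pair $\beta_{3i},\beta_{3j}$ would have $\cos^2=1/9$.

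Join two extensions of type $A$ by an edge when $\kappa=-1$. The Gram matrix of the $w_i$ is $I-G+\theta J$, where $G$ is the adjacency matrix and $J$ is the matrix of ones. Its determinant is linear in $\theta$.
\begin{itemize}
\item For the four graphs on three vertices its zeros are $-\frac13,0,\frac17,\frac13$.
\item For two disjoint edges on four vertices it vanishes identically.
\item For the other ten graphs on four vertices its zeros are $-\frac14,0,\frac16,\frac15,\frac14,\frac13,\frac25,\frac12$, the first belonging to the empty graph.
\end{itemize}
Our $\theta=k/(2k+1)$ takes none of these values, except $\frac25$ for $k=2$, when the graph is empty. So no three points of type $A$ are collinear, and four of them lie in a section only if they form two disjoint edges. In particular a section has at most four such points.

Next we describe the short lines, using $\alpha=\xi_1-\xi_3$. Each standard extension contains, besides $\Pi$, a triple through $\alpha$ of ratio $(1:k)$. An extension of type $C$ also has a centre, which is not such a triple.

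Consider a line with two points. By Proposition \ref{two}, the triple of either extension spans a subsystem of kind (a) with any thick plane through $\alpha$ of the other, different from $\Pi$. So both points are of type $A$, and $\kappa=0$.

Consider a line with three points. They are not all of type $A$. By the last assertion of Proposition \ref{four}, two of them are of type $A$, and their triples $v,v'$ span a subsystem of kind (c). Since $(v,v')=c+\kappa$, we have $\kappa=-1$.

So every short line passes through two points of type $A$. If a section has at most three points of type $A$, then by (H) it is a triangle of such points, with all $\kappa=0$.

If it has four, they form a quadrangle, and there are at most six short lines. By (H) the section has at most six points. Let $x$ be one of its other points. Every line joining $x$ to a vertex of the quadrangle contains a second vertex, whether it is short or not. So $x$ is the intersection of two opposite sides. At least one of these sides is short, so they are the two edges. Conversely, an edge is not a two-point line. Hence the section consists of the four vertices and the intersection point of the two edges, which is of type $C$.

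If there are no edges at all, we get $\A=A_{n,1}(k)$. Otherwise, by considering the sections through one edge, we see that there is a single extension $B_0$ of type $C$. All other extensions are of type $A$ and split into pairs $i,i'$, these pairs being the only edges. The span of a section is non-degenerate, so the Gram matrix shows that $w=(w_i+w_{i'})/2$ does not depend on the pair. The vectors
$$\hat f_a=\xi_a+w\quad(a=1,2,3),\qquad (w_i-w_{i'})/2\quad(\text{one for each pair})$$
are orthogonal, with squares $1,1,k,1,\dots,1$.

The extension $B_0$ is spanned by $\Pi$ and $w$, so its orthogonal basis is $f_a=\xi_a\pm w$ with a common sign. The subsystem of kind (c) attached to an edge has the centre $\langle\hat f_1,\hat f_3\rangle$. This thick plane lies in $B_0$ and is not a triple of ratio $(1:k)$. So it is the centre $\langle f_1,f_3\rangle$ of $B_0$, which forces $f_a=\hat f_a$. The extensions of $\Pi$ are therefore those of $C_{n,1}(\frac{k-1}2,0)$, and the proof is complete.
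\end{proof}

\section{Affine configurations and Huygens' Principle}

An affine locus configuration \cite[Section 5]{CFV} is a finite set of hyperplanes $(\alpha_i,x)+c_i=0$ with multiplicities, whose potential
$$u(x)=\sum_i\frac{m_i(m_i+1)(\alpha_i,\alpha_i)}{((\alpha_i,x)+c_i)^2}$$
satisfies the locus conditions along each hyperplane. Parallel hyperplanes are allowed. Rank and irreducibility refer to the normals $\alpha_i$.

\begin{prop}\label{aff}
The hyperplanes of an irreducible affine locus configuration of rank at least four have a common point.
\end{prop}

\begin{proof}
We use the isotropic projectivisation of \cite{CFV}. Adjoin an isotropic vector $e$ orthogonal to all $\alpha_i$. The vectors $\alpha_i+c_ie$ form an irreducible locus configuration, because its locus equations are the homogenised affine ones. If there is no common point, its span contains $e$. The span is then degenerate and has dimension at least five, contrary to Theorem \ref{main}.
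\end{proof}

Suppose that the equation $(\Box_{N+1}+u(x))\phi=0$ satisfies Huygens' Principle and that all its Hadamard coefficients are rational. By \cite[Theorem 6.2]{CFV}, $u$ is the potential of an affine locus configuration. By Proposition \ref{aff} and Theorem \ref{main}, each of its irreducible components of rank at least five is, up to a complex motion, one of the configurations (1)--(4). So any further irreducible example in this class has rank at most four.

\end{document}
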